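# A proof of Bobadilla's conjecture, and a conductor bound for the Milnor fibre

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a holomorphic germ on $\mathbb C^{n+1}$ whose critical locus $\Sigma$ is a curve. Fernández de Bobadilla conjectured that $\Sigma$ is smooth if the cohomology of the Milnor fibre is constant along it. We prove this in every dimension and for all transversal types, in Massey's form: $\beta_f=0$ implies that $\Sigma$ is smooth. The conjecture follows from a lower bound for the top Betti number $b_n$ of the Milnor fibre. For instance, if $\Sigma$ is irreducible and Gorenstein, then $b_n\ge\mu(\Sigma)$. The proof uses a splitting in the category of mixed Hodge modules that resembles the Siersma–Tibăr splitting of vanishing homology.

## 1. Introduction

Let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$, $n\ge1$, be a holomorphic germ whose reduced critical locus $\Sigma$ has dimension one. Let $F_f$ be its Milnor fibre and put $b_k=\dim\tilde H^k(F_f,\mathbb Q)$. Only $b_{n-1}$ and $b_n$ can be nonzero.

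Each branch $C$ of $\Sigma$ has a transversal singularity, which is an isolated singularity in $n$ variables. Let $\mu_C$ be its Milnor number. Its vanishing cohomology forms a local system $L_C$ on $C\setminus0$, with *vertical monodromy* $A_C$. The group $\tilde H^{n-1}(F_f)$ injects into $\bigoplus_C\ker(A_C-1)$ [Si1]. Massey's invariant [M1] is
$$\beta_f=b_n-b_{n-1}+\sum_C\mu_C\ \ge\ b_n .$$

**Conjecture** (Fernández de Bobadilla; in this form Massey [M1], see also [HM]). *If $\beta_f=0$, then $\Sigma$ is smooth.*

The hypothesis is equivalent to $\tilde H^n(F_f,\mathbb Z)=0$ and $\tilde H^{n-1}(F_f,\mathbb Z)\cong\bigoplus_C\mathbb Z^{\mu_C}$ [M1, Theorem 5.4].

### Previous results

- Lê and Massey [LM] proved smoothness under the stronger hypothesis $b_{n-1}=\sum_C\mu_C\operatorname{mult}_0C$. This extends the non-splitting theorem of Gabrielov, Lazzeri and Lê.
- Massey [M1] proved that $\beta_f=0$ forces $\Sigma$ to be irreducible.
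- Hepler and Massey [HM] proved the conjecture for $n=1$; see also Siersma [Si2]. They also proved it, under a transversality assumption, when the polar curve is cut out of the polar surface by one equation. They showed that it is preserved by adding an isolated singularity in new variables.

The general case is recorded as open in [M2].

The conjecture arose from Lê's conjecture on surfaces in $\mathbb C^3$ whose link is a sphere. Portilla Cuadrado [P] has reduced that conjecture to three cases and announced their solution. It concerns $n=2$ and unibranch transversal types. We neither use nor prove it.

### New results

**Theorem A.** *The conjecture holds for all $n\ge1$. More precisely, $\beta_f=0$ if and only if $\Sigma$ is smooth and, for a generic linear form $z_0$, the functions $f|_{z_0=t}$ form a $\mu$-constant family along $\Sigma$.*

For a reduced curve germ $D$, let $\tilde{\mathcal O}_D$ be the normalization of its local ring $\mathcal O_D$. The conductor $\mathfrak c_D$ is the largest $\tilde{\mathcal O}_D$-submodule of $\mathcal O_D$. Put
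$$\ell(D)=\dim_{\mathbb C}\mathcal O_D/\mathfrak c_D .$$
Then $\ell(D)=0$ exactly when $D$ is smooth. If $D$ is Gorenstein, for example a complete intersection, then $\ell(D)=\delta(D)$.

Let $\alpha_C$ be the least spectral number of the transversal singularity along $C$. Put $\alpha=\min_C\alpha_C$, and let $\Sigma'$ be the union of the branches with $\alpha_C=\alpha$. Thus $\Sigma'=\Sigma$ if $\Sigma$ is irreducible, or if all branches have the same transversal type.

**Theorem B.** *For every $f$ with one-dimensional critical locus:*

1. *$b_n\ge\ell(\Sigma')$;*
2. *$b_n\ge2\ell(C)$ for each branch $C$ of $\Sigma'$;*
3. *$\beta_f\ge2\ell(\Sigma')+\sum_C\operatorname{rank}(A_C-1)$, where the sum is over all branches of $\Sigma$.*

So an irreducible $\Sigma$ is smooth as soon as $b_n\le1$, with no assumption on $b_{n-1}$ or on the monodromy. If $\Sigma$ is irreducible and Gorenstein, then $b_n\ge2\delta(\Sigma)=\mu(\Sigma)$. Theorem C in §6 extends these bounds to admissible deformations.

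### Method

Siersma and Tibăr [ST] cut the vanishing homology into a part over the punctured critical curve, governed by the maps $A_C-1$, and parts at special points. They use this to bound $b_{n-1}$.

We make a similar cut for the mixed Hodge module of vanishing cycles. The part over the punctured curve then produces modules over the *normalization* of $\Sigma$, and the special point contributes a vector space of dimension $b_n$. On the other hand, the graded pieces of the Hodge filtration are those of a filtration of $\mathcal O_{\mathbb C^{n+1}}$ by ideals. Comparing the two descriptions bounds the conductor.

That filtration is Saito's microlocal $V$-filtration [S4]. The idea of extracting normality from its first graded piece is due to Schnell and Yang [SY], who generalized Kawamata's theorem on minimal log canonical centres.

## 2. Results used from Hodge theory

Let $X$ be a small ball about $0$, and let $z_0$ be a linear form with $\Sigma\cap\{z_0=0\}=\{0\}$. Let $j$ be the inclusion of $X\setminus\{z_0=0\}$ in $X$. For each branch $C$, let $\pi_C:\Delta_C\to X$ be its normalization. We trivialize $\omega_X$ by the standard volume form.

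A *module* will mean a graded-polarizable analytic mixed Hodge module together with an automorphism $T$ of finite order. Morphisms commute with $T$. We identify modules supported at a point with mixed Hodge structures.

Put $e(a)=\exp(-2\pi ia)$. A subscript $e(a)$ denotes the corresponding eigenspace of $T$. For a mixed Hodge structure $H$ with such an automorphism, and $a\in\mathbb Q$, put
$$H^{[a]}=\operatorname{Gr}_{\mathsf F}^{\lfloor n+1-a\rfloor}H_{e(a)} .$$
Then $\sum_a\dim H^{[a]}=\dim H$, and $H(-1)^{[a]}=H^{[a+1]}$.

Let $H$ be the vanishing cohomology of an isolated singularity in $n$ variables. Its spectral numbers are the $a$ with $\operatorname{Gr}_{\mathsf F}^{\lfloor n-a\rfloor}H_{e(a)}\ne0$, that is, with $H^{[a+1]}\neq0$. They are positive and symmetric about $n/2$ [St]. Hence
$$0<\alpha\le n/2. \tag{1}$$

For a module $M$ on a manifold $Y$, let $(\mathcal M,\mathsf F)$ be the underlying filtered right $\mathcal D$-module. Put $q(a)=-\lfloor n+1-a\rfloor$ and define the coherent sheaves
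$$G^a(M)=\operatorname{Gr}^{\mathsf F}_{q(a)}\mathcal M_{e(a)},\qquad
Q^a(M)=\operatorname{coker}\big(G^{a-1}(M)\otimes\mathcal T_Y\to G^a(M)\big).$$
Thus $Q^a(M)=\mathcal H^0\operatorname{Gr}^{\mathsf F}_{q(a)}\operatorname{DR}(\mathcal M_{e(a)})$.

We use the following standard facts.

**(H1) Strictness** [S1, §5.1]. Modules form an abelian category, and morphisms are strict for $\mathsf F$. So $G^a$ is exact and $Q^a$ is right exact.

**(H2) Finite direct images** [S1, 2.3.7], [S2, 2.14]. For a finite map $\pi$ of manifolds, $\pi_*$ is exact on modules and commutes with $\operatorname{Gr}^{\mathsf F}\operatorname{DR}$. Hence $Q^a(\pi_*M)=\pi_*Q^a(M)$. In particular:

- $Q^a(H)=H^{[a]}$ if $H$ is supported at $0$;
- the stalk $Q^a(\pi_{C*}M)_0$ is an $\tilde{\mathcal O}_C$-module.

**(H3) Vanishing cycles** [S1, §§3.2, 3.4, 5.1]. Let $\mathcal B=\bigoplus_{k\ge0}\mathcal O_X\partial_t^k$ be the direct image of $\mathcal O_X$ under the graph embedding of $f$. Coordinate vector fields act by
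$$\partial_i(g\,\partial_t^k)=(\partial_ig)\,\partial_t^k-(\partial_if)g\,\partial_t^{k+1}. \tag{2}$$
Put $P_p\mathcal B=\bigoplus_{k\le p}\mathcal O_X\partial_t^k$. Let $V^\bullet$ be the decreasing, discrete Kashiwara–Malgrange filtration, indexed so that $\partial_tt-\gamma$ is nilpotent on $\operatorname{Gr}_V^\gamma\mathcal B$. Then
$$\partial_t:P_p\operatorname{Gr}_V^{\gamma+1}\mathcal B\xrightarrow{\ \sim\ }P_{p+1}\operatorname{Gr}_V^{\gamma}\mathcal B\qquad(\gamma<0,\ p\in\mathbb Z). \tag{3}$$

The vanishing cycles of $\mathbb Q_X[n+1]$ form a module $\Phi$ supported on $\Sigma$, with $\mathcal H^k(\Phi)_0=\tilde H^{n+k}(F_f)$. The automorphism $T$ is the semisimple part of the Milnor monodromy. For $0\le\gamma<1$, its $e(\gamma)$-eigenmodule is $\omega_X\otimes\operatorname{Gr}_V^\gamma\mathcal B$. On it, $\mathsf F_q$ is induced by $P_{q+n}$ if $\gamma>0$, and by $P_{q+n+1}$ if $\gamma=0$. In our notation this says
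$$G^{p+\gamma}(\Phi)=\operatorname{Gr}^P_p\operatorname{Gr}_V^\gamma\mathcal B\qquad(p\in\mathbb Z,\ 0\le\gamma<1). \tag{4}$$

**(H4) The branches** [S2, 2.11, 2.24, 3.27], [DMST]; compare [S3]. On $C\setminus0$ we have $\Phi=L_C[1]$. Here $L_C$ is an admissible variation of mixed Hodge structure, whose general fibre is Steenbrink's mixed Hodge structure for the transversal singularity.

Let $E_C^!$ and $E_C^*$ be the $!$-extension and the $*$-extension of $L_C[1]$ to $\Delta_C$. Then
$$j_!j^*\Phi=\bigoplus_C\pi_{C*}E_C^!,\qquad j_*j^*\Phi=\bigoplus_C\pi_{C*}E_C^*,$$
and $z_0$ acts bijectively on the $\mathcal D$-module of $j_*j^*\Phi$. There is an exact sequence
$$0\to\ker(A_C-1)\to E_C^!\to E_C^*\to\operatorname{coker}(A_C-1)(-1)\to0. \tag{5}$$
The spaces $\ker(A_C-1)$ and $\operatorname{coker}(A_C-1)$ are a substructure and a quotient of the limit mixed Hodge structure of $L_C$. On each eigenspace of $T$, this limit has the same $\mathsf F$-graded dimensions as a general fibre.

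**(H5) Duality** [S2, 2.6]. There are monodromy-invariant dualities $\mathbb D\Phi_{\ne1}\cong\Phi_{\ne1}(n)$ and $\mathbb D\Phi_1\cong\Phi_1(n+1)$. The functor $\mathbb D$ exchanges $j_!$ and $j_*$.

Fact (H5) is needed only for the factor $2$ in Theorem B, and not for Theorem A.

## 3. A filtration of the structure sheaf

The next lemma is known [S4], [SY]. We include the proof to fix the indices.

**Lemma 1.** *There is a discrete decreasing filtration of $\mathcal O_X$ by coherent ideals $\mathcal V^a$, $a\ge0$, such that $\mathcal V^0=\mathcal O_X$ and*
$$G^a(\Phi)=\mathcal V^a/\mathcal V^{>a}.$$
*The image of $G^{a-1}(\Phi)\otimes\mathcal T_X$ in $G^a(\Phi)$ is represented by functions vanishing on $\Sigma$.*

*Proof.* For $p\ge0$, let $I_p^\gamma$ be the ideal of coefficients of $\partial_t^p$ in the sections of $P_p\mathcal B\cap V^\gamma\mathcal B$. Then
$$\operatorname{Gr}^P_p(\mathcal B/V^\gamma\mathcal B)=\mathcal O_X/I_p^\gamma .$$
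By (3), $\partial_t$ maps $P_p(\mathcal B/V^1\mathcal B)$ bijectively onto $P_{p+1}(\mathcal B/V^0\mathcal B)$ for every $p$. Taking $p=-1$ gives $I_0^0=\mathcal O_X$. Passing to graded pieces gives $I_p^1=I_{p+1}^0$ for $p\ge0$.

We may therefore put $\mathcal V^{p+\gamma}=I_p^\gamma$ for $0\le\gamma\le1$. The formula for $G^a(\Phi)$ is (4). By (2), $\partial_i$ acts on the graded pieces as multiplication by $\pm\partial_if$, which vanishes on $\Sigma$. ∎

**Lemma 2.** *Let $x\in C\setminus0$. Then $G^a(\Phi)_x=0$ for $a<\alpha_C$, and $G^{\alpha_C}(\Phi)_x\ne0$.*

*Proof.* On the punctured disc, the right $\mathcal D$-module of $L_C[1]$ has $\mathsf F_q=\omega\otimes\mathsf F^{-q-1}$. Since $-q(a)-1=\lfloor n-a\rfloor$, the vector bundle $G^a(L_C[1])$ is nonzero exactly when $a$ is a transversal spectral number.

Near $x$, the module $\Phi$ is the direct image of $L_C[1]$ under a closed embedding. If $N$ is the normal bundle, then locally
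$$G^a(\Phi)\cong\bigoplus_{k\ge0}G^{a-k}(L_C[1])\otimes\operatorname{Sym}^kN .$$
The assertion follows. ∎

Let $D$ be a nonempty union of branches of $\Sigma'$. By Lemma 1, restriction of functions gives $\mathcal O_{X,0}$-linear surjections
$$\rho^a:Q^a(\Phi)_0\twoheadrightarrow\mathcal V^a\mathcal O_D/\mathcal V^{>a}\mathcal O_D\qquad(a\ge0). \tag{6}$$
By Lemma 2, $\mathcal V^{>\alpha}$ is a proper ideal at every point of $D\setminus0$. Its sections therefore vanish on $D$. So for $a=\alpha$, (6) becomes
$$\rho^\alpha:Q^\alpha(\Phi)_0\twoheadrightarrow\mathcal V^\alpha\mathcal O_D\subset\mathcal O_D. \tag{7}$$

## 4. Splitting at the special point

Consider the natural morphisms
$$j_!j^*\Phi\xrightarrow{\ u\ }\Phi\xrightarrow{\ v\ }j_*j^*\Phi .$$
Their kernels and cokernels are supported at $0$. Taking stalks gives
$$\ker u=\tilde H^{n-1}(F_f),\qquad \operatorname{coker}u=H:=\tilde H^n(F_f).$$
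Put $H^!=\ker v$ and
$$K=\bigoplus_C\ker(A_C-1),\qquad K'=\bigoplus_C\operatorname{coker}(A_C-1)(-1).$$
By (5), the kernel–cokernel sequence of the composite $vu$ begins
$$0\to\tilde H^{n-1}(F_f)\to K\to H^!\to H\to K'. \tag{8}$$
This is a Hodge-theoretic form of the variation sequence of [Si1] and [ST, Proposition 4.1]. By (H4) and the definition of $\alpha$,
$$K^{[a]}=0\ \text{ for }a<\alpha+1,\qquad (K')^{[a]}=0\ \text{ for }a<\alpha. \tag{9}$$

Write $h(a)=\dim H^{[a]}$ and $\kappa=\dim K-b_{n-1}$. Then
$$b_n=\sum_ah(a),\qquad\beta_f=b_n+\kappa+\sum_C\operatorname{rank}(A_C-1). \tag{10}$$

**Proposition 3.**

1. *For each $a$ there is an exact sequence of $\mathcal O_{X,0}$-modules*
$$\bigoplus_CN_C^a\to Q^a(\Phi)_0\to H^{[a]}\to0,$$
*where $N_C^a$ is an $\tilde{\mathcal O}_C$-module, and $N_C^a=0$ if $a<\alpha$.*
2. *For each branch $C$ there is a surjection of coherent sheaves $Q^\alpha(\Phi)\to\mathcal R_C$ that is an isomorphism along $C\setminus0$, and such that $(\mathcal R_C)_0$ is an $\tilde{\mathcal O}_C$-module.*
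3. *We have $h(n+1-a)=h(a)$ for $a<\alpha$, and $h(n+1-\alpha)\ge h(\alpha)-\kappa$.*

*Proof.* Let $E_C$ be the image of $E_C^!\to E_C^*$.

(1) Apply the right exact functor $Q^a$ to $j_!j^*\Phi\to\Phi\to H\to0$, and put $N_C^a=Q^a(\pi_{C*}E_C^!)_0$. This is an $\tilde{\mathcal O}_C$-module by (H2).

Suppose $a<\alpha$. By Lemma 2, the coherent subsheaf $\mathsf F_{q(a)}$ of the $e(a)$-eigenmodule of $\pi_{C*}E_C$ is supported at $0$. It is thus killed by a power of $z_0$. But $z_0$ acts injectively, since $\pi_{C*}E_C\subset j_*j^*\Phi$. So this subsheaf is zero, and $Q^a(\pi_{C*}E_C)=0$.

Also $Q^a(\ker(A_C-1))=0$ by (9). Sequence (5) and right exactness now give $N_C^a=0$.

(2) Let $M$ be the image of $\Phi\to\pi_{C*}E_C^*$. It contains the image of $\pi_{C*}E_C^!$, which is $\pi_{C*}E_C$. So $M/\pi_{C*}E_C$ is a $T$-stable mixed Hodge substructure of
$$E_C^*/E_C=\operatorname{coker}(A_C-1)(-1).$$
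Let $\tilde M\subset E_C^*$ be its preimage. Since $\pi_{C*}$ is exact, $M=\pi_{C*}\tilde M$. The surjection $\Phi\to M$ is an isomorphism along $C\setminus0$. By (H1) and (H2), $\mathcal R_C=Q^\alpha(M)$ has the required properties.

(3) By (H5), $H^!_{\ne1}\cong(H_{\ne1})^\vee(-n)$ and $H^!_1\cong(H_1)^\vee(-n-1)$, with inverse eigenvalues paired. The sum $\lfloor a\rfloor+\lfloor n+1-a\rfloor$ equals $n$ for $a\notin\mathbb Z$ and $n+1$ for $a\in\mathbb Z$. Hence
$$\dim(H^!)^{[a]}=h(n+1-a).$$

By (8) and (9), the map $(H^!)^{[a]}\to H^{[a]}$ is bijective for $a<\alpha$. This gives the first assertion.

By (8), the kernel of $H^!\to H$ has dimension $\kappa$. Since $\dim H^!=\dim H$, the cokernel has dimension $\kappa$ too. This gives the second assertion. ∎

## 5. Proofs of Theorems A and B

**Lemma 4.** *Let $D$ be a union of branches of $\Sigma$, let $C$ be any branch of $\Sigma$, and let $N$ be an $\tilde{\mathcal O}_C$-module. Every $\mathcal O_{X,0}$-linear map $\varphi:N\to\mathcal O_D$ has image in $\mathfrak c_D$.*

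*Proof.* Embed $\mathcal O_D$ in the product of the fraction fields of its branches $C'$. Let $\varphi_{C'}$ be the components of $\varphi$.

If $C'\ne C$, some function vanishes on $C$ but not identically on $C'$. It kills $N$, so $\varphi_{C'}=0$.

If $C\subset D$, write $w\in\tilde{\mathcal O}_C$ as $g_1/g_2$ with $g_1,g_2\in\mathcal O_C$. For $m\in N$,
$$g_2\,\varphi_C(wm)=\varphi_C(g_1m)=g_1\,\varphi_C(m).$$
Thus $\varphi_C$ is $\tilde{\mathcal O}_C$-linear.

It follows that $\varphi(N)$ is an $\tilde{\mathcal O}_D$-submodule of $\mathcal O_D$. So it lies in the conductor. ∎

### Proof of Theorem B

Put $\sigma=\sum_{a<\alpha}h(a)$, and let $D$ be a nonempty union of branches of $\Sigma'$. By Proposition 3(1), $\dim Q^a(\Phi)_0=h(a)$ for $a<\alpha$. Since $\mathcal V^0=\mathcal O_X$, the surjections (6) give
$$\dim\mathcal O_D/\mathcal V^\alpha\mathcal O_D\le\sigma. \tag{11}$$

*Part 1.* Take $D=\Sigma'$. Let $\mathfrak a\subset\mathcal V^\alpha\mathcal O_D$ be the image of $\bigoplus_CN_C^\alpha$ under (7). By Lemma 4, $\mathfrak a\subset\mathfrak c_D$. By Proposition 3(1), $\mathcal V^\alpha\mathcal O_D/\mathfrak a$ is a quotient of $H^{[\alpha]}$. Together with (11), this gives
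$$\ell(\Sigma')\le\dim\mathcal O_D/\mathfrak a\le\sigma+h(\alpha)\le b_n. \tag{12}$$

*Part 2.* Take $D=C$, a branch of $\Sigma'$. The kernel of $Q^\alpha(\Phi)\to\mathcal R_C$ is a coherent sheaf whose support does not contain $C$. Its stalk at $0$ is therefore killed by a function that is nonzero in the domain $\mathcal O_C$. Hence $\rho^\alpha$ vanishes on this kernel and factors through $(\mathcal R_C)_0$.

By Lemma 4 and (7), $\mathcal V^\alpha\mathcal O_C\subset\mathfrak c_C$. So $\ell(C)\le\sigma$ by (11).

By (1), the ranges $a\le\alpha$ and $a\ge n+1-\alpha$ are disjoint. Proposition 3(3) now gives
$$b_n\ge\sum_{a<\alpha}\big(h(a)+h(n+1-a)\big)=2\sigma\ge2\ell(C).$$

*Part 3.* Include the term $a=\alpha$ in the last sum. By Proposition 3(3) and (12),
$$b_n\ge2\big(\sigma+h(\alpha)\big)-\kappa\ge2\ell(\Sigma')-\kappa .$$
The assertion follows from (10). ∎

### Proof of Theorem A

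Suppose $\beta_f=0$. Then $b_n=0$, and the $T$-equivariant injection of $\tilde H^{n-1}(F_f)$ into the sum of the transversal vanishing cohomologies is bijective.

We first recall why $\Sigma$ is irreducible [M1]. By A'Campo's theorem [A], the monodromy at any critical point has Lefschetz number zero. Hence $T$ has trace $(-1)^n$ on each transversal vanishing cohomology. Since $b_n=0$, it also has trace $(-1)^n$ on $\tilde H^{n-1}(F_f)$. So there is exactly one branch.

Therefore $\Sigma'=\Sigma$. Theorem B(1) gives $\ell(\Sigma)=0$, so $\Sigma$ is smooth.

For the remaining assertions, let $z_0$ be generic and let $\Gamma$ be the relative polar curve of $(f,z_0)$. The standard formulas [HM, §2] are
$$\beta_f=\big(\Gamma\cdot\{\partial f/\partial z_0=0\}\big)_0-\sum_C\mu_C(\operatorname{mult}_0C-1),$$
$$\mu_0(f|_{z_0=0})=\big(\Gamma\cdot\{z_0=0\}\big)_0+\sum_C\mu_C\operatorname{mult}_0C .$$
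For smooth $\Sigma$ they show that the conditions $\beta_f=0$, $\ 0\notin\Gamma$, and $\mu_0(f|_{z_0=0})=\mu_\Sigma$ are equivalent. This proves both directions. ∎

## 6. Admissible deformations

Let $n\ge2$, and let $f_s$ be an admissible deformation of $f$ in the sense of [ST, §3]. This means that the family is stratified topologically trivial on the boundary of the Milnor ball.

The critical set of $f_s$ consists of isolated points $r\in R$, with Milnor numbers $\mu_r$, and a curve with components $\Sigma_i$. Let $g_i$ be the genus of the normalization of $\Sigma_i$, let $\tau_i\ge1$ be its number of boundary circles, and let $\mu_i$ be its transversal Milnor number.

Let $S$ be the finite set of special points of the curve, including its singular points. For $q\in S$, let $\ell_q$, $\beta_q$ and $b_{k,q}$ denote the invariants $\ell(\Sigma')$, $\beta$ and $b_k$ of the germ of $f_s$ at $q$.

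**Theorem C.** *For every admissible deformation,*
$$b_n\ge\sum_{r\in R}\mu_r+\sum_{q\in S}\ell_q,\qquad
\beta_f\ge\sum_{r\in R}\mu_r+2\sum_{q\in S}\ell_q+2\sum_i(g_i+\tau_i-1)\mu_i .$$

The first inequality strengthens [ST, Proposition 5.2], which says that $R$ is empty when $b_n=0$.

*Proof.* Let $\gamma_i$ be the number of local branches of $\Sigma_i$ at points of $S$. The Euler characteristic formula [ST, Proposition 3.3] reads
$$b_n-b_{n-1}=\sum_r\mu_r+\sum_q(b_{n,q}-b_{n-1,q})+\sum_i(2g_i+\tau_i+\gamma_i-2)\mu_i .$$
The boundary circles correspond to the branches of $\Sigma$, so $\sum_C\mu_C=\sum_i\tau_i\mu_i$. Also
$$\sum_q\beta_q=\sum_q(b_{n,q}-b_{n-1,q})+\sum_i\gamma_i\mu_i.$$
Combining these identities gives
$$\beta_f=\sum_r\mu_r+\sum_q\beta_q+2\sum_i(g_i+\tau_i-1)\mu_i. \tag{13}$$
Theorem B(3), applied at each $q$, gives the second inequality.

For the first, use the decomposition of [ST, §3]. Let $(\mathcal X,\mathcal A)$ be the Milnor data at the special points. Let $(\mathcal Y,\mathcal B)$ be the data over the curve $\Sigma^*$ obtained by removing small balls about them, and let $(\mathcal Z,\mathcal C)$ be the intersection. By [ST, (3.3) and Proposition 3.4], $b_n=\sum_r\mu_r+\operatorname{rank}W$, where $W=H_{n+1}(\mathcal X\cup\mathcal Y,\mathcal A\cup\mathcal B)$ fits into an exact sequence
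$$H_{n+1}(\mathcal Z,\mathcal C)\to H_{n+1}(\mathcal X,\mathcal A)\oplus H_{n+1}(\mathcal Y,\mathcal B)\to W .$$

The second component of the first map is $H_1(\partial'\Sigma^*;L)\to H_1(\Sigma^*;L)$. Here $\partial'\Sigma^*$ is the union of the small circles, and $L$ is the local system of transversal vanishing homology. Every component of $\Sigma^*$ has an outer boundary circle, so $H_2(\Sigma^*,\partial'\Sigma^*;L)=0$. This second component is therefore injective.

Hence $H_{n+1}(\mathcal X,\mathcal A)$ injects into $W$, and $b_n\ge\sum_r\mu_r+\sum_qb_{n,q}$. Now apply Theorem B(1) at each $q$. ∎

## 7. Sharpness, and higher-dimensional critical loci

**Equality occurs.** For $f=xyz$, the curve $\Sigma=\Sigma'$ is the union of the coordinate axes, so $\ell(\Sigma')=1$. The Milnor fibre is $(\mathbb C^*)^2$, and all $A_C$ are trivial. Thus $b_2=1$ and $\beta_f=2$, so parts 1 and 3 of Theorem B are equalities.

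The deformation $xyz(x+y+z-s)$ of [ST, §5.4] has six critical lines, four triple points and one Morse point. By (13), $\beta_f=9$, so the second inequality of Theorem C is an equality.

**One cannot replace $\Sigma'$ by $\Sigma$ in Theorem B(1).** Take $f=z(x^2z-y^3)$. Then $\Sigma$ is the union of the $x$-axis and the $z$-axis. The transversal types are $A_5$ and $A_2$, with least spectral numbers $2/3$ and $5/6$.

With $w=xz$, the Milnor fibre is $\{w^2-zy^3=1,\ z\ne0\}$. It fibres over $\mathbb C^*$ with fibre $\{w^2-y^3=1\}$. The monodromy multiplies $y$ by a primitive cube root of unity, and it has no invariants in $H^1$ of the fibre. So $b_2=0$, although $\ell(\Sigma)=1$. The curve $\Sigma'$ is the $x$-axis, which is smooth, as the theorem requires.

For critical loci of any dimension, the theorem of Schnell and Yang gives a qualitative analogue of Theorem A.

**Proposition 5.** *Let $f$ be a germ whose critical locus $\Sigma$ has dimension $d\ge1$. Suppose that its perverse sheaf of vanishing cycles is $\mathbb Q_\Sigma^\mu[d]$. Then $\Sigma$ is normal and has rational singularities.*

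*Proof.* This perverse sheaf is self-dual and has stalk cohomology only in degree $-d$. It is therefore $\mathrm{IC}_\Sigma^{\oplus\mu}$, and its stalks show that $\Sigma$ is locally irreducible. Every subquotient of its $\mathcal D$-module is then a sum of copies of the intersection cohomology module. So every nonzero coherent $\mathcal O_X$-submodule of such a subquotient has support $\Sigma$.

The structure sheaf of the centre of minimal exponent is such a submodule: it is the lowest Hodge piece of a weight-graded piece of the vanishing cycles [SY, §1]. So the centre has support $\Sigma$. By [SY, Theorem 1.9], the centre is reduced and normal, with rational singularities. ∎

For $d=1$ this gives a second proof of the smoothness step in Theorem A. We do not know whether $\Sigma$ must be smooth when $d\ge2$.
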